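\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\e{\varepsilon}
\def\Ric{{\rm Ric}}
\def\Vol{{\rm Vol}\,}

\begin{document}

\centerline{\large\bf Static black holes without fall-off conditions,}
\centerline{\large\bf volume growth and Israel theorem}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Israel theorem is proved in every dimension without fall-off conditions on the metric or the lapse. A complete static vacuum solution with a compact, possibly disconnected, horizon is the Schwarzschild--Tangherlini solution if the volume of large balls exceeds a fixed fraction $\nu_n<1$ of the Euclidean value. In five dimensions the optimal fraction is $1/2$. For spin manifolds, uniqueness up to quotients holds above $1/4$, which is also optimal. In four dimensions we replace completeness by one scalar condition on the equipotential surfaces. We also prove that a black hole asymptotic to a Boost is a Boost, which answers a question of Reiris.
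\end{abstract}

\section{Introduction}

The Israel theorem \cite{isr} singles out the Schwarzschild metric among static vacuum solutions with a regular horizon. It assumes that in some coordinates the metric and its derivatives approach the flat values at prescribed rates. The extensions to several horizons \cite{bm} and to higher dimensions \cite{gis} keep this assumption.

Iofa \cite{iofa} examined the assumption for an axisymmetric metric with a supertranslation field \cite{cl}. He found that Israel's argument goes through in spite of the non-standard form of that metric at infinity. The metric in question is known in advance to be diffeomorphic to the Schwarzschild metric. One may ask what has to be assumed at infinity about an arbitrary solution.

In four dimensions the strongest answer is due to Reiris \cite{rei}, following Anderson \cite{and00}. A complete orientable solution with compact horizon is the Schwarzschild solution, a Boost (a toroidal quotient of the Rindler wedge), or of Myers/Korotkin--Nicolai type. In the last case the horizons are spheres and the solution approaches a Kasner metric with unbounded lapse. Reiris left open whether this Kasner metric can be a Boost. The solutions with a circle symmetry were classified in \cite{rp}.

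In higher dimensions the weakest asymptotic conditions known to us are those of Cederbaum, Cogo, Leandro and dos Santos \cite{ccls}, who extend \cite{am}. They need a chart in which the metric tends to the flat one together with two scaled derivatives, and an expansion of the lapse in this chart. They also need a connected horizon and an upper bound on its total scalar curvature.

In this note we remove all these assumptions. At infinity we assume only completeness and a lower bound on the volume of large balls. The behavior of the lapse, the topology of the end, the decay of the curvature and the asymptotic coordinates are then derived from the field equations. The main outside tools are the regularity theory of Einstein metrics \cite{and90,cc,cn} and the positive mass theorem. In four dimensions, where the volume criterion follows from \cite{rei}, we obtain two further results. One does not assume completeness, and the other settles the question about the Boost.

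Section 2 states the theorems, and Section 3 gives the solutions which show their sharpness. In Sections 4 and 5 we find the form of a solution at infinity, and in Section 6 we prove uniqueness. Section 7 contains the four-dimensional results and the application to supertranslations. The decay of the Kretschmann scalar is established in the Appendix.

\section{Conditions of the theorems}

Let $ds^2=-V^2dt^2+g$, where $g$ is a Riemannian metric on a connected manifold $\Sigma$ of dimension $n\geq3$. The vacuum equations are
\be\label{vac}
V\,\Ric=\nabla^2V,\qquad \Delta V=0 .
\ee
The conditions are the following.
\begin{enumerate}
\item The horizon $H=\partial\Sigma$ is compact and non-empty. The fields $g,V$ are smooth up to $H$, with $V=0$ on $H$ and $V>0$ elsewhere.
\item $(\Sigma,g)$ is complete as a metric space.
\end{enumerate}
By (\ref{vac}), $H$ is totally geodesic and $|\nabla V|$ is a positive constant on each of its components. On the double $D\Sigma$ across $H$, the metric and the odd extension of $V$ are smooth (see \cite{fr}, Theorem A).

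Fix an interior point $o$, and put $r=d(o,\cdot)$ and $B_R=\{r<R\}$. With $\omega_n$ the volume of the Euclidean unit ball, define
\be
\nu=\liminf_{R\to\infty}\frac{\Vol B_R}{\omega_nR^n},\qquad
\nu_n=\sup_{Y}\frac{|Y|}{|S^k|}.
\ee
The supremum is over closed connected manifolds $Y$ of dimension $2\leq k\leq n-1$, with $\Ric_Y=(k-1)g_Y$, which are not isometric to the unit sphere. For $k\leq3$ such $Y$ have constant curvature, so $\nu_3=\nu_4=1/2$. In general $\nu_n<1$, because Einstein metrics of almost maximal volume are smoothly close to the round one \cite{and90}, which is isolated.

For any closed $Y$ of dimension $n-1$ with $\Ric_Y=(n-2)g_Y$, Eqs.~(\ref{vac}) are solved by
\be\label{tang}
g=\frac{d\varrho^2}{V^2}+\varrho^2g_Y,\qquad V^2=1-\frac{2m}{\varrho^{n-2}},\qquad m>0 .
\ee
The Schwarzschild--Tangherlini solution corresponds to $Y=S^{n-1}$. We identify solutions which differ by a constant factor in $V$.

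\medskip\noindent
{\bf Theorem 1.} {\it Assume conditions 1, 2 and $\nu>0$. Then $V$ tends to a positive constant at infinity, and $\pi_1(\Sigma)$ is finite. If $\nu>\nu_n$, the solution is Schwarzschild--Tangherlini. More generally, if $|\pi_1(\Sigma)|\,\nu>\nu_n$, it is (\ref{tang}) with $Y=S^{n-1}/\pi_1(\Sigma)$.}

\medskip\noindent
{\bf Theorem 2.} {\it Assume conditions 1, 2 and $\nu>0$. For $n=4$, $\Sigma$ has one end, asymptotic to $\mathbb R^4/\Gamma$, and $\nu=1/|\Gamma|$. The solution is (\ref{tang}) with $Y=S^3/\Gamma$ in each of the following cases:

(a) $\Sigma$ is spin and $\nu>1/4$;

(b) $V$ has no critical points, as in Israel's formulation;

(c) the end is simply connected.

\noindent
For $n=5$ the solution is Schwarzschild--Tangherlini if $\nu>1/2$ and the distant equipotential surfaces are diffeomorphic to $S^4$.}

\medskip
Completeness can be replaced by a condition on the field strength.
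\begin{enumerate}
\item[$2'$.] $V<1$, the sets $\{V\leq v\}$ are compact for $v<1$, and along some sequence of regular values $v\to1$
\be\label{mean}
\int_{V=v}|\nabla V|^{2-\frac1{n-1}}\,d\sigma\to0 .
\ee
\end{enumerate}

\noindent
{\bf Theorem 3.} {\it (a) Conditions 1 and $2'$ imply condition 2. If $n=3$ and $\Sigma$ is orientable, they imply that the solution is Schwarzschild.

(b) Let $n=3$, let $\Sigma$ be orientable, and assume conditions 1 and 2. Suppose that outside a compact set $\Sigma=(x_0,\infty)\times T^2$, and that for a flat metric $g_T$ on $T^2$ the differences $g-dx^2-g_T$ and $V-x$ decay, with all derivatives, faster than any power of $x$. Then the solution is a Boost.}

\section{Vacuum solutions with non-standard asymptotics}

The solution (\ref{tang}) has $\nu=|Y|/|S^{n-1}|$. Hence the bound $\nu>\nu_n$ in Theorem 1 is optimal whenever the supremum defining $\nu_n$ is approached with $k=n-1$. This is so for $n=3,4$, where one takes $Y=\mathbb{RP}^{n-1}$, and whenever $\nu_n>\nu_{n-1}$. The latter holds for $n=5$, because $\mathbb{CP}^2$ has volume ratio $3/4$. We do not determine the numerical value of $\nu_n$ for $n\geq5$.

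L\"u, Mei and Pope (\cite{lmp}, Section 3) found, for each integer $k\geq3$, a regular static vacuum black hole with $n=4$, horizon $S^3$, and an end asymptotic to $\mathbb R^4/\mathbb Z_k$. It has $\nu=1/k$ and is not of the form (\ref{tang}). The Killing vectors which vanish on its three axes satisfy $\ell_1=k\ell_2+\ell_3$. Thus $\Sigma$ is the plane bundle over $S^2$ of Euler number $\pm k$ with a ball removed, and it is spin exactly for even $k$.

The case $k=4$ shows that the bound in Theorem 2(a) is optimal. The case $k=3$ shows that the spin condition cannot be omitted. For $n=4$ the only value of $\nu$ at which we do not decide uniqueness up to quotients is $\nu=1/2$, with $\Sigma$ not spin.

The assumption $\nu>0$ cannot be omitted in Theorem 2(b),(c). The neutral Kaluza--Klein black hole of \cite{dm} is complete and is foliated by equipotential three-spheres, but these are squashed, and $\nu=0$.

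\section{Lapse and volume at infinity}

In Sections 4--6 we assume conditions 1, 2 and $\nu>0$. The letters $C,c$ denote positive constants. Put
$$
U=\ln V,\qquad L=\Delta+\nabla U\cdot\nabla,\qquad d\mu=V\,d{\rm vol}.
$$
The operator $L$ is the Laplacian of the Ricci-flat metric ${\bf g}=V^2d\tau^2+g$ on functions independent of $\tau$. By (\ref{vac}), $LU=0$ and $\Ric-\nabla^2U=dU\otimes dU$. For $Lu=0$ the Bochner formula therefore reads
\be\label{boch}
\tfrac12L|\nabla u|^2=|\nabla^2u|^2+(\nabla U\cdot\nabla u)^2 .
\ee

{\it Comparison along geodesics.} A shortest path between interior points does not meet $H$. Otherwise it would be a geodesic of $D\Sigma$ tangent to $H$, and would lie in $H$.

Let $J(s,\xi)\,ds\,d\xi$ be the volume element in polar coordinates about an interior point $x$. We set $J=0$ once the geodesic with direction $\xi$ stops minimizing or reaches $H$. Along the geodesic $\Ric(\partial_s,\partial_s)=U''+U'^2$. So the Riccati inequality for $h=J'/J$ gives, for $y=h+U'$,
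\be\label{ric}
y'\leq-\frac{h^2}{n-1}-U'^2\leq-\frac{y^2}{n}.
\ee
Hence $y\leq n/s$, and $JV/s^n$ is non-increasing. This gives the doubling property $\mu(B(x,2s))\leq2^{n+1}\mu(B(x,s))$. By the segment inequality of \cite{cc}, whose proof uses only this monotonicity, it also gives
\be\label{poin}
\inf_{a\in\mathbb R}\int_{B(x,s)}(u-a)^2d\mu\leq Cs^2\int_{B(x,2s)}|\nabla u|^2d\mu .
\ee

We need a second consequence of (\ref{ric}), obtained as in \cite{ww}. Since $2sh-s^2h^2/(n-1)\leq n-1$, we have $(s^2y)'\leq n-1+2sU'$. Integration gives $y\leq(n-1)/s+2\bar U'$, where $\bar U(s)=s^{-1}\int_0^sU$. Therefore
\be\label{q}
q(s,\xi)=s^{1-n}JVe^{-2\bar U}\ \ \hbox{is non-increasing in $s$},\qquad q(0,\xi)=1/V(x).
\ee

We also use the known estimate \cite{and00,case,rei}
\be\label{grad}
|\nabla U|\leq C/r\qquad\hbox{for large }r .
\ee
To recall its proof, put $a=r(x)/2$, $d=d(x,\cdot)$ and $\eta=a^2-d^2$. At the maximum of $\eta^2|\nabla U|^2$ on $B(x,a)$, the inequalities $L|\nabla U|^2\geq2|\nabla U|^4$ and $Ld\leq n/d$ (in the barrier sense) give $\eta^2|\nabla U|^2\leq(2n+14)a^2$.

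{\it Limit of the lapse.} On a minimizing geodesic from $o$, Eq.~(\ref{grad}) gives $U(s')\leq U(s)+C\ln(s/s')+C$ for $0<s'\leq s$ and large $s$. Hence $\bar U\leq U+C$, and (\ref{q}) yields
$$
J\leq Cs^{n-1}V .
$$
The part of $B_R$ where $V<\e$ thus has volume at most $C\e R^n+C$. Choosing $\e$ small compared with $\nu$, we obtain
\be\label{mu}
\mu(B_R)\geq cR^n\qquad\hbox{for large }R .
\ee

Consider the Dirichlet form $\int|\nabla u|^2d\mu$ with no boundary condition at $H$. By \cite{sturm}, completeness, doubling and (\ref{poin}) have two consequences. First, for some $\alpha>0$, every solution of $Lu=0$ on $\Sigma$ which is $O(r^\alpha)$ is constant. Second, the Green function exists and satisfies
$$
G(x,x')\leq C\int_{d(x,x')}^\infty\frac{s\,ds}{\mu(B(x',s))}
$$
when the integral converges.

Let $\tilde U$ be smooth, constant near $H$, and equal to $U$ for large $r$. Then $L\tilde U$ has compact support, and $\int G\,L\tilde U\,d\mu=O(r^{2-n})$ by (\ref{mu}). The function $\tilde U+\int G\,L\tilde U\,d\mu$ is annihilated by $L$ and is $O(\ln r)$ by (\ref{grad}), so it is constant. After multiplying $V$ by a constant we have
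\be\label{lim}
U=O(r^{2-n}),\qquad V<1,
\ee
where the inequality follows from the maximum principle.

{\it Volume of balls.} Let $q_\infty(\xi)=\lim_{s\to\infty} q(s,\xi)$. By (\ref{lim}), $s^{1-n}JV$ is at most $q\leq1/V(x)$, and it tends to $q_\infty$ for each $\xi$. Dominated convergence shows that $\nu$ is a true limit, and that $\int q_\infty d\xi=\nu|S^{n-1}|$ for every center $x$. For distant $x$, $U$ is uniformly small on $B(x,r(x)/2)$. Since $q\geq q_\infty$, we get
\be\label{nc}
\Vol B(x,s)\geq(\nu-o(1))\,\omega_ns^n,\qquad s\leq r(x)/2,\quad r(x)\to\infty .
\ee
Call a geodesic which minimizes for all $s>0$ a ray. In all other directions $q$ is eventually zero. By dominated convergence, the points of $B_R$ which are not on a ray from $o$ have measure $o(R^n)$. Together with (\ref{nc}) this gives
\be\label{ray}
d(x,\ \hbox{union of the rays from }o)=o(r(x)).
\ee

{\it Fundamental group.} We use the counting argument of \cite{pi}. Eq.~(\ref{q}) holds on the universal cover, so there a ball of radius $R$ about a lift of $o$ has $\mu$-measure at most $\omega_nR^n/V(o)$. Any $N$ deck transformations place $N$ disjoint lifts of $B_R$ in such a ball of radius $R+C_N$. Letting $R\to\infty$ gives $N\nu\leq1/V(o)$. Thus $\pi_1(\Sigma)$ is finite. The universal cover satisfies conditions 1 and 2, and its volume ratio is $|\pi_1(\Sigma)|\nu$.

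\section{Transformation to asymptotically flat coordinates}

In this section we suppose in addition that $n\leq4$ or $\nu>\nu_{n-1}$.

Take any sequence $R_j\to\infty$ and put $g_j=R_j^{-2}g$. By doubling, a subsequence of $(\Sigma,g_j,o)$ has a Gromov--Hausdorff limit $(X,o)$. By (\ref{ray}), every point of $X$ lies on a ray from $o$. The metrics $V^2d\tau^2+g_j$ with $\tau\in\mathbb R$ are Ricci-flat. By (\ref{lim}) they converge locally to $\mathbb R\times(X\setminus\{o\})$, and by (\ref{nc}) they do not collapse.

We use the following local facts about non-collapsed limits of Ricci-flat metrics of dimension $n+1$.
\begin{itemize}
\item Volumes converge. Tangent cones, and their own tangent cones, are metric cones, and they split isometrically along any line \cite{cc}.
\item Near a point with a Euclidean tangent cone the limit is smooth, and so is the convergence \cite{and90,cc}.
\item A limit cone $\mathbb R^l\times C(Z)$ with $l\geq(n+1)-3$ is Euclidean \cite{cn}.
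\end{itemize}

{\it Smoothness of the limit.} A tangent cone of $\mathbb R\times(X\setminus\{o\})$ splits off $\mathbb R^2$. One line comes from $\tau$, and the other from the ray through the point. Suppose that such a cone $\mathbb R^l\times C(Z)$, $l\geq2$, is not Euclidean. If $Z$ has a singular point, we pass to a tangent cone there, which increases $l$. After finitely many steps $Z$ is a smooth closed Einstein manifold of dimension $k=n-l\leq n-2$, and it is not the unit sphere. The third fact gives $k\geq3$, and $Z$ is connected by the splitting property. Eq.~(\ref{nc}) and volume convergence give $|Z|/|S^k|\geq\nu$. This is impossible both for $n\leq4$ and for $\nu>\nu_{n-1}$.

Since the sequence $R_j$ was arbitrary, the curvature of ${\bf g}$ satisfies $|\nabla^k{\bf Rm}|\leq C_kr^{-2-k}$. The slices $\tau=const$ are totally geodesic, so the same bounds hold for $g$. Thus $g_j$ converges smoothly on $X\setminus\{o\}$. The limit is Ricci-flat, by (\ref{vac}) and (\ref{lim}).

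{\it The limit is a cone.} Let $\rho$ be the distance from $o$ in $X$. Laplacian comparison shows that $\Delta\rho-(n-1)/\rho$ is a non-positive measure on $X\setminus\{o\}$. Since $\Vol\{\rho<s\}=\nu\omega_ns^n$, its integral against any $\zeta(\rho)$ with $\zeta\in C_c^\infty(0,\infty)$ is
$$
-n\nu\omega_n\int_0^\infty(\zeta s^{n-1})'ds=0 .
$$
So $\Delta\rho=(n-1)/\rho$, and $\rho$ is smooth. The Bochner formula gives $|\nabla^2\rho|^2=(n-1)/\rho^2$, which means that the level sets are umbilic. The limit metric is therefore $d\rho^2+\rho^2g_Y$, where $Y$ is closed and
\be\label{Y}
\Ric_Y=(n-2)g_Y,\qquad |Y|=\nu|S^{n-1}| .
\ee

The manifold $Y$ is connected. Otherwise consider the function which rises linearly from $0$ to $1$ across $\e<\rho<2\e$ over one component of $Y$, and vanishes over the others. Transferring it to $\Sigma$ and applying (\ref{poin}) on $B_{R_j}$ gives $c\leq C\e^{n-2}$, which is false for small $\e$. In particular, $\Sigma$ has one end.

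Put $w=-U>0$. By (\ref{lim}), a subsequence of $R_j^{n-2}w$ converges smoothly to a harmonic function on the cone bounded by $C\rho^{2-n}$. Expansion in eigenfunctions on $Y$ shows that this function is $m\rho^{2-n}$. Conservation of the flux of $\nabla V$ gives $(n-2)m|Y|=\int_H|\nabla V|\,d\sigma$. So $m$ is positive and independent of the sequence, and
\be\label{w}
w=(m+o(1))\,r^{2-n},\qquad |\nabla w|=((n-2)m+o(1))\,r^{1-n}.
\ee
It follows that the distant equipotential surfaces are diffeomorphic to $Y$, and the end is diffeomorphic to $(0,\infty)\times Y$.

There are three cases in which $Y$ is necessarily $S^{n-1}/\Gamma$.
\begin{enumerate}
\item[(i)] If $\nu>\nu_n$, then $Y=S^{n-1}$ by (\ref{Y}).
\item[(ii)] If $n\leq4$, then $Y$ has constant curvature, and $\nu=1/|\Gamma|$.
\item[(iii)] If $n=5$, $\nu>1/2$ and $Y$ is diffeomorphic to $S^4$, then $Y$ is round. Indeed, by Gursky's theorem \cite{gur}, a non-round metric on $S^4$ with $\Ric_Y=3g_Y$ has at most one third of the round volume.
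\end{enumerate}

{\it Coordinates.} In these cases all the limits are flat, so $r^2|{\bf Rm}|\to0$. The Appendix improves this to $|{\bf Rm}|=O(r^{-2-\e})$. Theorem 1.1 of \cite{bkn} states that an end with such curvature decay and Euclidean volume growth has a chart $(\mathbb R^n\setminus{\rm ball})/\Gamma$ in which $g_{ij}-\delta_{ij}=O(|x|^{-\sigma})$ in the weighted $C^{1,\alpha}$ norm, for some $\sigma>0$.

To improve the rate we use the metric $\gamma=V^{2/(n-2)}g$, for which
$$
\Ric_\gamma=\frac{n-1}{n-2}\,dU\otimes dU,\qquad \Delta_\gamma U=0 .
$$
On the cover of the end take asymptotic $\gamma$-harmonic coordinates \cite{bar}, made $\Gamma$-equivariant by averaging. The system is then elliptic, so the estimates below can be differentiated. With $\Delta_0$ the flat Laplacian,
$$
\Delta_0\gamma_{ij}=O(|x|^{-2-2\sigma}+|x|^{2-2n}),\qquad \Delta_0U=O(|x|^{-n-\sigma}).
$$
Each inversion of $\Delta_0$ replaces $\sigma$ by any number less than $\min(2\sigma,n-2)$. Once $2\sigma>n-2$, it gives
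$$
\gamma_{ij}=\delta_{ij}+A_{ij}|x|^{2-n}+O(|x|^{2-n-\e}).
$$
The harmonic gauge requires $(A_{ij}-\frac12A_{kk}\delta_{ij})x^j=0$ for all $x$, and hence $A=0$. We arrive at
\be\label{as}
\begin{aligned}
V&=1-m|x|^{2-n}+O(|x|^{2-n-\e}),\\
g_{ij}&=\Big(1+\frac{2m}{n-2}|x|^{2-n}\Big)\delta_{ij}+O(|x|^{2-n-\e}).
\end{aligned}
\ee

\section{Mass inequality and spherical symmetry}

Consider a smooth complete scalar-flat metric on $D\Sigma$ whose two ends have the form of $g$ in (\ref{as}), each with its own mass parameter. The positive mass theorem states that the parameter of an end is non-negative in either of two situations:
\begin{enumerate}
\item[(A)] $\Gamma$ is trivial (\cite{sy} for $n\leq7$, and \cite{all} for all $n$);
\item[(B)] the manifold is spin, and the induced spin structure on the flat model of that end admits a non-zero parallel spinor \cite{wit}.
\end{enumerate}
We show that in both situations the solution is (\ref{tang}). The argument combines the doubling of \cite{bm} with the variation of the mass used in \cite{sy}.

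Let $g_\lambda=g+\lambda\beta$, where the symmetric tensor $\beta$ has compact support in the interior of $\Sigma$. Let ${\cal R}_\lambda$ be the scalar curvature of $g_\lambda$, and put
$$
E_\lambda(u)=\int_{D\Sigma}\big(a_n|\nabla u|^2_{g_\lambda}+{\cal R}_\lambda u^2\big)\,d{\rm vol}_{g_\lambda},\qquad a_n=\frac{4(n-1)}{n-2}.
$$
Since ${\cal R}_0=0$, the Sobolev inequality makes this form coercive for small $\lambda$. Label the end of $\Sigma$ by $+$ and its mirror image by $-$. Let $u^\pm_\lambda>0$ minimize $E_\lambda$ among functions which tend to $1$ at the end $\pm$ and to $0$ at the other end. At the end $+$ we have $u_\lambda^+=1+b(\lambda)|x|^{2-n}+\dots$, and integration by parts gives
$$
E_\lambda(u_\lambda^+)=-a_n(n-2)|Y|\,b(\lambda).
$$

For $\e>0$ the metric $(u_\lambda^++\e u_\lambda^-)^{4/(n-2)}g_\lambda$ is complete and scalar-flat. We apply the mass inequality at the end $+$ and let $\e\to0$. This gives
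\be\label{mass}
m+2b(\lambda)\geq0 .
\ee
For $\lambda=0$ we have $u_0^+=(1+V)/2$, so (\ref{mass}) is an equality. Hence $b'(0)=0$. Since $u_0^+$ is a critical point of $E_0$, the first variation of the total scalar curvature gives
$$
0=\frac{d}{d\lambda}\Big|_{0}E_\lambda(u_0^+)=-\int(u_0^+)^2\langle\Ric_{\hat g},\beta\rangle_g\,d{\rm vol}_g,\qquad \hat g=(u_0^+)^{\frac4{n-2}}g .
$$
As $\beta$ is arbitrary, $\hat g$ is Ricci-flat on $\Sigma$. By (\ref{vac}) and the conformal transformation of the Ricci tensor, this means
\be\label{hess}
\nabla^2V=\frac{2V}{(n-2)(1-V^2)}\big(|\nabla V|^2g-n\,dV\otimes dV\big).
\ee

Define $\varrho$ by $V^2=1-2m/\varrho^{n-2}$. Contracting (\ref{hess}) with $\nabla V$ shows that $\varrho^{n-1}|\nabla V|$ is constant. By (\ref{w}) the constant is $(n-2)m$, so $|\nabla\varrho|=V$. The tangential part of (\ref{hess}) shows that, along the gradient lines, the metric of the equipotential surfaces is $\varrho^2$ times a fixed metric. The limit $\varrho\to\infty$ identifies that metric with $g_Y$. Thus the solution is (\ref{tang}).

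We can now complete the proof of Theorem 1. Its first assertions were proved in Section 4. If $\nu>\nu_n$, we are in case (i) and situation (A). If $|\pi_1(\Sigma)|\nu>\nu_n$, the same applies to the universal cover. The deck transformations are then isometries of the Schwarzschild--Tangherlini slice, so they form a subgroup of $O(n)$ acting freely on $S^{n-1}$.

In Theorem 2 the statement for $n=5$ follows from (iii) and (A), and the form of the end for $n=4$ follows from (ii). In case (c), $\Gamma$ is trivial. In case (b), the gradient flow of $V$ gives $\Sigma\cong[0,1)\times Y$, so $|\pi_1(\Sigma)|\nu=1$ and Theorem 1 applies.

In case (a), $D\Sigma$ is spin and $|\Gamma|\leq3$. Suppose that $\Gamma=\mathbb Z_k$ with $k=2$ or $3$. The spin structure lifts a generator of $\Gamma$ to an element $(p_1,p_2)$ of $Spin(4)=SU(2)\times SU(2)$ with $p_1^k=p_2^k=1$. It acts on unit quaternions by $z\mapsto p_1zp_2^{-1}$. The action is free, so $p_1$ and $p_2$ are not conjugate. For $k=2,3$ all elements of order $k$ in $SU(2)$ are conjugate, so one of the $p_i$ equals $1$. The constant spinors of the corresponding chirality descend to the end, and we are in situation (B). This proves Theorem 2.

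\section{Completeness and the four-dimensional case}

{\it Proof of Theorem 3(a).} Put $L_*=\Delta-\nabla U\cdot\nabla$ and $p=(n-2)/(n-1)$. Eqs.~(\ref{vac}) and the Kato inequality for harmonic functions give
$$
\tfrac12L_*|\nabla V|^2=|\nabla^2V|^2\geq\frac n{n-1}\big|\nabla|\nabla V|\big|^2,\qquad L_*(V^2)=0 .
$$
Hence $L_*|\nabla V|^p\geq0$ where $\nabla V\neq0$. This is the local inequality behind the identities of \cite{isr,mrs,ccls}. We use it without evaluating a boundary term at infinity.

Choose $A>\max_H|\nabla V|^p$ and put
$$
\phi=\max\{|\nabla V|^p-A(1-V^2),\,0\},\qquad I(v)=\int_{V=v}\phi\,|\nabla V|\,d\sigma .
$$
The function $\phi$ vanishes near $H$, and $L_*\phi\geq0$ in the sense of distributions. The operator $L_*$ is symmetric with respect to $V^{-1}d{\rm vol}$. For $0\leq\zeta\in C_c^\infty(0,1)$ the coarea formula therefore gives
$$
0\leq\int\phi\,L_*\big(\zeta(V^2)\big)\,V^{-1}d{\rm vol}=2\int_0^1\zeta''(s)\,I(\sqrt s)\,ds .
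$$
So on regular values $I$ agrees with a convex function of $v^2$. This function vanishes near $v=0$, and hence is non-decreasing. By (\ref{mean}) it is identically zero. Thus $\phi=0$, that is,
$$
|\nabla V|\leq A^{1/p}(1-V^2)^{1/p}.
$$
The proper function $-\ln(1-V)$ then has bounded gradient, so $\Sigma$ is complete. For $n=3$ the classification \cite{rei} applies. Among its three classes only the Schwarzschild solutions have bounded $V$.

\medskip
{\it Proof of Theorem 3(b).} Suppose that the solution is not a Boost. By \cite{rei}, all components of $H$ are then spheres. By Poincar\'e duality, the image of $H^1(\Sigma;\mathbb R)$ in $H^1(T^2;\mathbb R)$ is one-dimensional. So there is a closed, non-exact one-form $\alpha_0$ which vanishes near $H$ and, for large $x$, equals a parallel unit form of $g_T$.

The function $F=V^{-1}{\rm div}(V\alpha_0)$ decays faster than any power of $x$. Also $\int Fd\mu=0$, because the flux of $V\alpha_0$ through the tori tends to zero. Inequality (\ref{poin}) was derived without using $\nu>0$. Applied on the balls $B_{2^j}$, it shows that $u\mapsto\int Fu\,d\mu$ is bounded in the norm $\|du\|=(\int|du|^2d\mu)^{1/2}$. The Riesz theorem gives a weak solution of $Lu=-F$ with $\|du\|<\infty$.

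Near a component of $H$ with $|\nabla V|=\kappa$, give $\tau$ the period $2\pi/\kappa$. The metric ${\bf g}$ then closes smoothly, and $u$ is a smooth harmonic function of it. Hence $H$ contributes no boundary term below.

The form $\alpha=\alpha_0+du$ is locally the differential of a function annihilated by $L$. Let $\chi$ be a cutoff equal to $1$ up to $x=R$ and to $0$ for $x\geq2R$, with $|L\chi|\leq CR^{-2}$. The region $R\leq x\leq2R$ has $\mu$-measure $O(R^2)$. By (\ref{boch}),
$$
\begin{aligned}
\int\chi\big(|\nabla\alpha|^2+\langle\alpha,dU\rangle^2\big)d\mu
&=\frac12\int(|\alpha|^2-1)L\chi\,d\mu\\
&\leq CR^{-2}\big(R\|du\|+\|du\|^2+1\big).
\end{aligned}
$$
Letting $R\to\infty$, we find that $\alpha$ is parallel and orthogonal to $dV$. It is non-zero, because it is not exact. It therefore defines a nowhere vanishing vector field tangent to a two-sphere in $H$, which is impossible. This proves Theorem 3.

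\medskip
We return to the question raised by \cite{iofa}. Suppose that conditions 1 and 2 hold, and that in some chart $\mathbb R^n\setminus{\rm ball}$ on an end
$$
\Lambda^{-1}\delta\leq g\leq\Lambda\delta ,
$$
with nothing assumed about $V$ or about the derivatives of $g$. Then $\nu\geq\Lambda^{-n}$. The solution is Schwarzschild--Tangherlini if $\Lambda^n<1/\nu_n$. For $n=3,4$ this holds with any $\Lambda$, by (ii) and (A).

The supertranslation term $2C'(\theta)\,dr\,d\theta$ in the metric of \cite{iofa} has norm $O(1/r)$, so that metric has $\nu=1$. Its spherical symmetry is thus a special case of Theorem 1. More generally, $\nu$ is invariant under all diffeomorphisms, so no large transformation can affect the hypotheses of the theorem.

\section{Appendix: decay of the Kretschmann scalar}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}

Let $K=|{\bf Rm}|$, so that $K^2$ is the Kretschmann scalar. We assume (\ref{w}) and $r^2K\to0$, and prove that $K=O(r^{-an})$ for every $a<1$. The use of a refined Kato inequality follows \cite{bkn}. The integral curvature bound assumed there is not available here, and we use powers of $w$ as barriers instead.

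The Ricci-flat metric ${\bf g}$ of dimension $n+1$ satisfies \cite{bkn,cgh}
$$
\tfrac12LK^2\geq|\nabla{\bf Rm}|^2-CK^3,\qquad |\nabla{\bf Rm}|^2\geq\frac{n+2}{n}|\nabla K|^2 .
$$
Where $K>0$, the function $f=K^{(n-2)/n}$ therefore obeys
\be\label{A1}
Lf\geq-C_0Kf .
\ee
Since $Lw=0$, Eq.~(\ref{w}) gives, for $0<a<1$ and large $r$,
\be\label{A2}
Lw^a=-a(1-a)\frac{|\nabla w|^2}{w^2}\,w^a\leq-\frac{c_a}{r^2}\,w^a<-C_0Kw^a .
\ee

Fix $a\in(2/n,1)$. Choose $r_0$ so that (\ref{A2}) holds on $r\geq r_0$ for both exponents $a$ and $2/n$. Choose $A>0$ with $f\leq Aw^a$ at $r=r_0$, and put $\psi=Aw^a+\e w^{2/n}$. The assumption $r^2K\to0$ means that $f=o(w^{2/n})$, so $f/\psi\to0$ at infinity.

Suppose that $f/\psi$ had a maximum $\lambda>1$ in $r>r_0$. At that point (\ref{A1}) and (\ref{A2}) would give
$$
0\geq L(f-\lambda\psi)>-C_0K(f-\lambda\psi)=0 ,
$$
a contradiction. Hence $f\leq\psi$. Letting $\e\to0$, we obtain $f\leq Aw^a$, that is, $K=O(r^{-an})$ with $an>2$.

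\end{document}
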